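\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ua}{\underline{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
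\newtheorem{question}[theorem]{Question}

\title{Highly transitive actions of $\Out(F_n)$ and of $\PSL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\ge 3$ the group $\Out(F_n)$ is highly transitive on the classes of generating $n$-tuples of any Tarski monster. More generally it is highly transitive on each orbit of redundant tuples of an infinite simple group that is not a quotient of a proper subgroup, and the last hypothesis cannot be dropped. We also show that $\PSL_n(\Z)$ has a faithful highly transitive action. In fact a countable Zariski dense subgroup of a real semisimple group without compact factors has such an action if and only if it satisfies no mixed identity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Highly transitive actions}
An action on an infinite set $\Omega$ is \emph{highly transitive} if its image is dense in $\Sym(\Omega)$, that is, if it is transitive on $k$-tuples of distinct points for all $k$. Garion and Glasner \cite{GG} proved that for $n\ge4$ the action of $\Out(F_n)$ on the $\Aut(G)$-classes of generating $n$-tuples of a Tarski monster $G$ is highly transitive. They left open whether this persists for $n=3$. They also left open the question that motivated them: whether $\SL_n(\Z)$, $n \ge 3$, has a highly transitive action, or even a permutation representation whose image is neither discrete nor precompact.

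Hull and Osin \cite{HO} later proved that a countable acylindrically hyperbolic group without nontrivial finite normal subgroups has a faithful highly transitive action. Gelander, Glasner and So\u{\i}fer \cite{GGS} proved the same for countable, center free, unbounded, Zariski dense subgroups of $\SL_2$ over a local field. The first theorem provides \emph{some} such action of $\Out(F_3)$, but gives no information on the action on generating triples. Neither theorem applies to $\SL_n(\Z)$, $n\ge3$. For these groups primitive actions were constructed in \cite{MS,GMe}, and to our knowledge no highly transitive action was known. We settle both questions.

\begin{theorem}\label{thm:intro}
Let $n\ge3$.
\begin{enumerate}
\item For every Tarski monster $G$, the action of $\Out(F_n)$ on the $\Aut(G)$-classes of generating $n$-tuples of $G$ is highly transitive.
\item The groups $\PSL_n(\Z)$ and $\PGL_n(\Z)=\Out(\Z^n)/\{\pm1\}$ admit faithful highly transitive actions.
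\end{enumerate}
\end{theorem}
\noindent The two parts are special cases of Theorems \ref{thm:main} and \ref{thm:linear} below.

\subsection{Notation}
Let $F_n=\langle x_1,\dots,x_n\rangle$ and $F_{n-1}=\langle x_1,\dots,x_{n-1}\rangle$. For a group $G$ let $d(G)$ be its minimal number of generators and $V_n(G)$ its set of generating $n$-tuples, identified with the epimorphisms $F_n\to G$. Put $\bar V_n(G)=V_n(G)/\Aut(G)$ and write $[g_1,\dots,g_n]$ for the class of a tuple. The group $\Out(F_n)$ acts on $\bar V_n(G)$ by precomposition. The Nielsen transformations $R_{i,j}$, $L_{i,j}$ and $I_i$ replace $g_i$ by $g_ig_j$, $g_jg_i$ and $g_i^{-1}$ respectively. An orbit is \emph{redundant} if it contains a class $[g_1,\dots,g_n]$ with $\langle g_1,\dots,g_{n-1}\rangle=G$. Redundant orbits exist exactly when $n>d(G)$.

\subsection{The main theorems}
By a \emph{Tarski monster} we mean an infinite simple group whose proper subgroups are all cyclic.

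\begin{definition}
A group $G$ is \emph{tight} if no proper subgroup of $G$ maps homomorphically onto $G$.
\end{definition}

An infinite simple group is tight if, for instance, all its proper subgroups are virtually solvable or residually finite. In particular Tarski monsters are tight.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated, infinite, tight simple group and let $n>d(G)$. Then $\Out(F_n)$ is highly transitive on every redundant orbit $\Omega\subset\bar V_n(G)$. Moreover its image is dense in the product $\prod_\Omega\Sym(\Omega)$ over all the redundant orbits.
\end{theorem}

\begin{corollary}\label{cor:tarski}
Let $G$ be a Tarski monster and $n\ge3$. Then $\Out(F_n)$ is highly transitive on $\bar V_n(G)$, and it is faithful exactly when $G$ satisfies no group law.
\end{corollary}
\begin{proof}
Any two noncommuting elements generate $G$, so $d(G)=2$. Transitivity on $\bar V_n(G)$ and the criterion for faithfulness are proved for all $n\ge3$ in \cite[Sections 3.1 and 4]{GG}. So $\bar V_n(G)$ is a single redundant orbit, and Theorem \ref{thm:main} applies.
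\end{proof}

The range of $n$ in the corollary is optimal, and the theorem is false for general simple groups.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item If $G$ is a periodic Tarski monster, then $\Out(F_2)$ is not $2$-transitive on $\bar V_2(G)$.
\item For every $n\ge3$ there are a $2$-generated infinite simple group $G$ and a redundant orbit in $\bar V_n(G)$ on which $\Out(F_n)$ is not $2$-transitive.
\end{enumerate}
\end{theorem}

\begin{definition}
A \emph{mixed identity} of a group $\Gamma$ is a nontrivial element $w(x)\in\Gamma*\langle x\rangle$ such that $w(\gamma)=1$ for all $\gamma\in\Gamma$.
\end{definition}

\begin{theorem}\label{thm:linear}
Let $\bG$ be the group of real points of a connected semisimple real algebraic group without compact factors, and let $\Gamma<\bG$ be countable and Zariski dense. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ has a faithful highly transitive action with free point stabilizers.
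\item $\Gamma$ has a faithful highly transitive action.
\item $\Gamma$ satisfies no mixed identity.
\end{enumerate}
If $\bG$ is simple and adjoint, then these conditions hold whenever $\Gamma$ is torsion free, and they hold for every $\Gamma$ when the absolute type of $\bG$ is $A$, $D$ or $E$.
\end{theorem}

Taking $\bG=\PGL_n(\R)$ gives Theorem \ref{thm:intro}(2). It also shows that $\PSL_n(\Z)$ has a maximal subgroup which is free. In other types torsion does matter.

\begin{corollary}
For $g\ge2$ the group $\PSp_{2g}(\Z)$ has no faithful highly transitive action, while each of its torsion free subgroups of finite index has one.
\end{corollary}
\begin{proof}
We only need a mixed identity. Let $s\in\Sp_{2g}(\Z)$ be a noncentral involution and $u$ a transvection. The symplectic form vanishes on $(v,sv)$ for every $v$. So for every $x$ the transvection $xux^{-1}$ commutes with its conjugate by $s$.
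\end{proof}

\subsection{Earlier work behind the proofs}
Finite groups are tight, and Theorem \ref{thm:main} is the infinite counterpart of the theorems of Gilman \cite{Gi} and Evans \cite{Ev} on alternating and symmetric actions of $\Out(F_n)$. Like them and \cite{GG} we use P.~Hall's argument on generation of powers of a simple group. We use it to produce Jordan sets for the closure of $\Out(F_n)$. The rest of the proof is in the spirit of the work of Adeleke and Neumann \cite{AN} on primitive Jordan sets, though we do not use their classification. The use of Whitehead graphs in Theorem \ref{thm:sharp}(2) is borrowed from Gelander and Minsky \cite{GMi}, who showed that the action on redundant representations in $\SL_2(\C)$ is not weakly mixing.

For Theorem \ref{thm:linear} we build a point stabilizer by the inductive scheme of \cite{HO,GGS}, which \cite{HO} traces to earlier work, including that of Chaynikov. The task is to find, in higher rank, a class of subgroups within which the induction can always continue. We use free subgroups whose limit sets have small Hausdorff dimension. Dey and Hurtado \cite{DH} used this kind of smallness to iterate ping-pong for a different purpose. The link between mixed identities and the small elements of Section \ref{sec:zariski} goes back to Tomanov \cite{To} and Gordeev \cite{Go}. The implication (2)$\Rightarrow$(3) is due to Hull and Osin.

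Sections 2--4 and Sections 5--6 can be read independently.

\section{Preliminary results}

\subsection{A criterion for high transitivity}
Two sets \emph{cross} if they meet and neither contains the other. For $\Sigma<\Sym(\Omega)$ and $U\subset\Omega$, let $\Sigma(U)$ be the subgroup fixing $\Omega\setminus U$ pointwise. Suppose we are given a $\Sigma$-invariant family of infinite subsets of $\Omega$, called \emph{lines}. A set is \emph{connected} if it is the union of a nonempty family of lines whose intersection graph is connected.

\begin{proposition}\label{prop:jordan}
Assume that
\begin{enumerate}
\item[(a)] $\Omega$ is connected;
\item[(b)] every line has infinite complement;
\item[(c)] for every line $L$ the group $\Sigma(L)$ is transitive on $L$, and every $S\subsetneq L$ with $|S|\ge2$ crosses one of its $\Sigma(L)$-translates.
\end{enumerate}
Then $\Sigma$ is highly transitive.
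\end{proposition}
\begin{proof}
If $U$ is connected then $\Sigma(U)$ is transitive on $U$. In particular $\Sigma$ is transitive. We will show that $\Omega\setminus\{x\}$ is connected for each $x$. The stabilizer $\Sigma_x$, with the lines that miss $x$, then satisfies (a)--(c) on $\Omega\setminus\{x\}$, and the proposition follows by induction.

A \emph{branch at $x$} is a maximal connected subset of $\Omega\setminus\{x\}$. Branches exist by (b) and transitivity. A connected set which meets a branch at $x$ either lies in that branch or contains $x$.

\smallskip\noindent\textbf{Step 1. If two branches cross, their union is $\Omega$.}
Let $M,M'$ be crossing branches at $x,x'$. Then $x\in M'$ and $x'\in M$. Let $B$ be a connected set that meets $U=M\cup M'$ and is not contained in it. If $B$ meets $M'$ then it contains $x'\in M$. So $B$ meets $M$ in any case, and therefore $x\in B$. The same applies to all $\Sigma(U)$-translates of $B$. As $\Sigma(U)$ is transitive on $U$, we get $U\subset B$. Thus no connected set crosses $U$.

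If $U\ne\Omega$, then by (a) some line $L$ meets $U$ and is not contained in it, so $U\subsetneq L$. By (c), $U$ crosses a translate of itself. That translate is connected, a contradiction.

\smallskip\noindent\textbf{Step 2. If a line $L$ meets a branch $M$ at $x$, then $L\subset M\cup\{x\}$.}
Assume $L\not\subset M$, so that $x$ belongs to $S=L\setminus M$. If $M\subset L$, then by (c) $M$ crosses a translate of itself inside $L\ne\Omega$, contrary to Step 1. Hence $M\setminus L\neq\emptyset$. If $|S|\ge2$, choose $g\in\Sigma(L)$ such that $gS$ crosses $S$. The branches $M$ and $gM$ share $M\setminus L$, and neither contains the other. Both miss the nonempty set $S\cap gS$, again contrary to Step 1.

\smallskip\noindent\textbf{Step 3.}
Let $M$ be a branch at $x$. By (a) some line meets $M$ without lying in it. By Step 2 the set $N=M\cup\{x\}$ is then connected, and it contains every line through a point of $M$. Since $\Sigma(N)$ is transitive on $N$, it also contains every line through $x$. By (a), $N=\Omega$.
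\end{proof}

\subsection{Two-sided translates}
\begin{lemma}\label{lem:cross}
Let $G$ be a finitely generated nonabelian simple group and $S\subsetneq G$ with $|S|\ge2$. Then $S$ crosses $sSt$ for some $s,t\in G$.
\end{lemma}
\begin{proof}
Otherwise any two translates $sSt$ are nested or disjoint. Lying in a common translate is then a bi-invariant equivalence relation. The class of $1$ is a nontrivial normal subgroup, so it is $G$. Thus the translates containing $1$ form a chain with union $G$. Replacing $S$ by one of them, we may assume that $S$ contains $1$ and a finite generating set.

Lying in a common right translate $St$ is a right invariant equivalence relation. The class of $1$ is a subgroup containing $S$, so again it is $G$. Hence for every $g$ there is $t$ with $1,g\in St$. Then $g\in gSt\cap St$, so $gS$ and $S$ meet and are nested. By symmetry $Sg$ and $S$ are nested. Given $s,t$, the set $S_1=S\cap sS$ is therefore a left translate of $S$, and so $S_1t$ meets $S_1$. It follows that $sSt$ meets $S$. Thus all the translates form a chain.

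Write $a\le b$ if every translate containing $b$ contains $a$. This is a bi-invariant total preorder. The elements equivalent to $1$ form a normal subgroup, proper since $S\ne G$, so $\le$ is a total order. But a nontrivial finitely generated bi-ordered group has a nontrivial abelian quotient: its largest proper convex subgroup is normal, and the quotient embeds in $\R$ by H\"older's theorem. This is a contradiction.
\end{proof}

\subsection{A theorem of Shunkov}
Shunkov \cite{Sh} proved that a periodic group containing an involution with finite centralizer is locally finite. Applying this to $G\rtimes\langle\tau\rangle$ gives the form we need.

\begin{theorem}[Shunkov]\label{thm:shunkov}
An automorphism $\tau$ of order two of a finitely generated infinite periodic group $G$ has infinitely many fixed points.
\end{theorem}

\section{Highly transitive actions of $\Out(F_n)$}

Let $G$ and $n$ be as in Theorem \ref{thm:main}; note that $n\ge3$. Let $\Sigma$ be the closure of the image of $\Out(F_n)$ in $\Sym(\bar V_n(G))$. It has the same orbits as $\Out(F_n)$. Fix a redundant orbit $\Omega$. For some $\ua=(a_1,\dots,a_{n-1})\in V_{n-1}(G)$ it contains the set
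$$L=\{[\ua,c]\ :\ c\in G\},$$
on which the $R_{n,j}$ generate a transitive group. Since $\ua$ generates $G$, the map $c\mapsto[\ua,c]$ is injective. We take the $\Sigma$-translates of $L$ as lines.

\subsection{Permutations supported on a line}
\begin{lemma}\label{lem:local}
For all $s,t\in G$, the permutation which sends $[\ua,c]$ to $[\ua,sct]$ and fixes every point of $\bar V_n(G)\setminus L$ belongs to $\Sigma$.
\end{lemma}
\begin{proof}
Let $\alpha:F_{n-1}\to G$ be given by $\ua$. Take finitely many points $[\phi_1],\dots,[\phi_k]$ outside $L$, and put $K_j=F_{n-1}\cap\ker\phi_j$. Suppose $\alpha(K_j)=1$. Then $\phi_j(x_i)\mapsto a_i$ defines an epimorphism $\phi_j(F_{n-1})\to G$. By tightness its domain is $G$, and by simplicity it is an automorphism. This puts $[\phi_j]$ in $L$, which is false. So the normal subgroup $\alpha(K_j)$ equals $G$.

Since $G$ is perfect, $\alpha$ maps $[\cdots[K_1,K_2],\dots,K_k]\subset\bigcap K_j$ onto $G$. Choose $u,w\in\bigcap K_j$ with $\alpha(u)=s$ and $\alpha(w)=t$. The automorphism $x_n\mapsto ux_nw$ agrees with the required permutation on $L$ and on all the $[\phi_j]$. As $\Sigma$ is closed, the lemma follows.
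\end{proof}

\subsection{The complement of a line}
\begin{lemma}\label{lem:coinfinite}
The set $\Omega\setminus L$ is infinite.
\end{lemma}
\begin{proof}
Suppose not. The classes $[c,a_2,\dots,a_{n-1},a_1]$, $c\in G$, are distinct points of $\Omega$. So for every $c$ outside a finite set $E$ there is $\sigma_c\in\Aut(G)$ that sends $a_1$ to $c$ and fixes $H=\langle a_2,\dots,a_{n-1}\rangle$ pointwise. In particular $H\ne G$. As $\langle H,c\rangle=G$ for $c\notin E$, every proper subgroup containing $H$ lies in $E$. Thus $H$ is finite, and it is nontrivial since $G$ is not cyclic.

Every nontrivial conjugacy class is infinite, so it meets $G\setminus E$. Hence all nontrivial elements have the same order as $a_1$. This order is finite because $H$ is, and it is not $2$ because $G$ is nonabelian. Choose $c$ with $c^{\pm1}\notin E$. Then $\sigma_{c^{-1}}\sigma_c^{-1}$ fixes $H$ and inverts $c$, so it has order two. Its fixed subgroup is proper and contains $H$, hence is finite. This contradicts Theorem \ref{thm:shunkov}.
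\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The maximal connected subsets partition $\Omega$ and are permuted by $\Sigma$. Let $U$ be the one containing $L$. For $j<n$ the transformations $R_{n,j},L_{n,j},I_n$ preserve $L$, while $R_{j,n},L_{j,n}$ fix the point $[\ua,1]\in L$. So all of them preserve $U$. They generate $\Aut(F_n)$, hence $U=\Omega$.

Thus $\Sigma(\Omega)$, acting on $\Omega$, satisfies condition (a) of Proposition \ref{prop:jordan}. Condition (b) is Lemma \ref{lem:coinfinite}, and (c) follows from Lemmas \ref{lem:cross} and \ref{lem:local}. So the closed group $\Sigma(\Omega)$ is all of $\Sym(\Omega)$. This holds for each redundant orbit, hence $\Sigma$ contains $\prod_\Omega\Sym(\Omega)$. \qed

\section{Concerning the hypotheses}

In this section we prove the two parts of Theorem \ref{thm:sharp}.

\subsection{Rank two}
Let $G$ be a periodic Tarski monster. The element $\iota=-I$ of $\Out(F_2)=\GL_2(\Z)$ sends $[a,b]$ to $[a^{-1},b^{-1}]$. If it fixed $[a,b]$, some $\tau\in\Aut(G)$ would invert $a$ and $b$. Here $\tau^2=1$, and $\tau\ne1$ as $G$ is not dihedral. The fixed subgroup of $\tau$ would be proper, hence finite, contrary to Theorem \ref{thm:shunkov}. So $\iota$ has no fixed points. As $\iota$ is a square, $|\bar V_2(G)|\ge4$. As $\iota$ is central, its orbits form an invariant partition into pairs. Hence the action is not $2$-transitive. \qed

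\subsection{Simple groups that are not tight}
Let $n\ge3$. Put $y=x_2$ and $t=x_n$, and let $|\cdot|$ be the syllable length in $F_n=F_{n-1}*\langle t\rangle$. Fix a reduced word $u\in F_{n-1}$ that begins and ends with $y$ and contains every reduced two-letter word of $F_{n-1}$. Let $W$ be the set of nontrivial reduced words of $F_n$ containing neither $u$ nor $u^{-1}$. Let $W_0\subset W$ consist of the words whose first and last letters lie in $\{t^{\pm1}\}$. Conjugation by a high power of $t$ takes any given word of $W$ into $W_0$. For each $i$ fix a conjugate $s_i\in W_0$ of $x_i$ with $|s_i|\le3$.

Call the elements $uy^m$, $m\ge1$, and their inverses \emph{markers}. No marker is a syllable of a word in $W_0$. Consider the relators
\begin{align}
& tz_1\,tz_2\cdots tz_{50}\,x_i && (i\ne2,n),\label{eq:rel1}\\
& (s_iz_1vz_1^{-1})(vz_2vz_2^{-1})\cdots(vz_{50}vz_{50}^{-1}) && (v\in W_0,\ 1\le i\le n).\label{eq:rel2}
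\end{align}
In each relator $z_1,\dots,z_{50}$ stand for distinct elements $uy^m$ that are used in no other relator. In \eqref{eq:rel1} the syllable $z_{50}x_i$ and its inverse also count as markers.

The symmetrized set of these relators satisfies the condition $C'(1/6)$ over the free product. Indeed, among three successive markers of a relator there are two successive ones with different indices. Such an ordered pair occurs only once in all the cyclic relators and their inverses. So a piece contains at most two markers, apart from its first and last syllables. A piece of \eqref{eq:rel1} therefore has length at most $7$, out of $100$. A piece of \eqref{eq:rel2} has length at most $3|v|+10$, out of more than $99|v|+100$. Under $C'(1/6)$ the free factors embed in the quotient \cite[Section V.9]{LS}, so the quotient is nontrivial. Being finitely generated, it has a simple quotient $G$. Let $\phi:F_n\to G$ be the resulting epimorphism, with kernel $N$.

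If $N$ contained some $v\in W_0$, then by \eqref{eq:rel2} it would contain every $x_i$. So $N\cap W=\emptyset$. In particular $\phi(t)$ has infinite order. By \eqref{eq:rel1}, $G$ is generated by the images of $y$ and $tu$, which are part of a basis of $F_n$. So the orbit of $[\phi]$ is redundant.

Let $\beta\in\Aut(F_n)$ exchange $x_1$ and $x_n$. A nontrivial cyclically reduced word $w\in N\cap\beta(N)$ contains one of $u^{\pm1}$ and one of $\beta(u)^{\pm1}$. Its Whitehead graph has vertices $x_i^{\pm1}$ and an edge $\{a,b^{-1}\}$ for every cyclic two-letter subword $ab$. It therefore contains the complete graphs on $\{x_1^{\pm1},\dots,x_{n-1}^{\pm1}\}$ and on $\{x_2^{\pm1},\dots,x_n^{\pm1}\}$, so it is connected and has no cut vertex. By Whitehead's lemma \cite{St}, a word with such a graph lies in no proper free factor.

Thus the kernels of $[\phi]$ and $[\phi\beta]$ share no nontrivial element of a proper free factor. These two points are distinct, since $N$ itself contains such an element. On the other hand the orbit contains distinct points $[\ua,c]$ and $[\ua,c']$ with $\ua\in V_{n-1}(G)$, whose kernels share a nontrivial element of $F_{n-1}$. No automorphism takes the first pair to the second. \qed

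\section{Highly transitive actions of linear groups}

\subsection{A dynamical criterion}
Let $V$ be a Euclidean space of dimension at least two. For a nonzero endomorphism $A$, with operator norm $\|A\|$, put
$$\widehat A=A/\|A\|,\qquad \theta(A)=\|{\wedge^2}A\|/\|A\|^2 .$$
Thus $\theta(A)$ is the distance from $\widehat A$ to the endomorphisms of rank at most one. An endomorphism of rank one and norm one is written $vf$, with $v\in V$ and $f\in V^*$ unit vectors.

For $\Gamma<\GL(V)$ let $X$ be the set of pairs $(P_+,P_-)$ of rank one endomorphisms in the closure of $\{(\widehat g,\widehat{g^{-1}}):g\in\Gamma\}$. It is compact and invariant under exchanging the two entries. The group $\Gamma\times\Gamma$ acts on it: $(x,y)$ sends $(P_+,P_-)$ to the normalization of $(xP_+y^{-1},yP_-x^{-1})$.

\begin{proposition}\label{prop:linear}
Let $\Gamma<\GL(V)$ be countable and irreducible, with connected Zariski closure and $X\ne\emptyset$. Assume that
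\begin{itemize}
\item[$(*)$] for every $(P_+,P_-)\in X$ and every $\gamma\in\Gamma\setminus\{1\}$ there is $y\in\Gamma$ with $P_+y^{-1}\gamma yP_-\ne0$.
\end{itemize}
Then $\Gamma$ has a faithful highly transitive action with free point stabilizers.
\end{proposition}

We keep these hypotheses throughout the section. They imply that $\Gamma$ is strongly irreducible and proximal on $V$ and on $V^*$. Fix a fully supported probability measure on $\Gamma$ with a finite exponential moment. It has unique stationary measures $\nu$ on $\PP(V)$ and $\nu^*$ on $\PP(V^*)$. By uniqueness these give full mass to every nonempty closed invariant set. Guivarc'h's regularity theorem (\cite{Gu}, see also \cite[Chapter 14]{BQ}) provides $s,C_0>0$ such that
\begin{equation}\label{eq:holder}
\nu\{[v]:|qv|\le r\}\le C_0r^s,\qquad \nu^*\{[f]:|fp|\le r\}\le C_0r^s
\end{equation}
for all $r>0$, $q\in V^*$ and $p\in V$, where all vectors have norm one. We fix this $s$.

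\subsection{Sparse subgroups}
\begin{definition}
A subgroup $H<\Gamma$ with a given finite free basis, possibly empty, is \emph{sparse} if
\begin{enumerate}
\item[(S1)] there is $\delta>0$ such that $\|uw\|\ge\delta\|u\|\|w\|$ whenever the product of the reduced words $u,w\in H$ involves no cancellation;
\item[(S2)] $\sum_{h\in H}\theta(h)^s<\infty$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:position}
Let $H$ be sparse, $C\subset\Gamma$ finite and $D=CHC^{-1}\setminus\{1\}$. Then there are $(v_+f_+,v_-f_-)\in X$ and $0<\kappa\le1$ such that
$$|f_\eps\gamma v_{\eps'}|\ge\kappa\|\gamma\|\qquad\text{for all }\gamma\in D\text{ and }\eps,\eps'\in\{+,-\}.$$
\end{lemma}
\begin{proof}
By (S2), every limit of $\widehat{h_j}$ along a sequence of distinct elements of $H$ has the form $pq$, with unit vectors $p\in V$, $q\in V^*$. Let $\Lambda\subset\PP(V)$ and $\Lambda^*\subset\PP(V^*)$ be the compact sets of all $[p]$ and $[q]$ that arise.

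Fix $\ell$. Passing to a subsequence we may write $h_j=uw_j$ without cancellation, where $u$ has word length $\ell$. By (S1), $pq=\widehat uB$ with $\|B\|\le1/\delta$. So $p$ is within $\theta(u)/\delta$ of a line that depends only on $u$. Thus $\Lambda$ is covered by balls of radii $\theta(u)/\delta$, indexed by the words $u$ of length $\ell$. Letting $\ell\to\infty$, we see from (S2) that $\Lambda$ has zero $s$-dimensional Hausdorff measure. So does any translate $a\Lambda$, $a\in\Gamma$. By \eqref{eq:holder}, the set of $[f]$ that annihilate some point of $a\Lambda$ is $\nu^*$-null. Using suffixes instead of prefixes, the set of $[v]$ annihilated by some point of $\Lambda^*a$ is $\nu$-null.

Let $X_0\subset X$ be a minimal nonempty closed $\Gamma\times\Gamma$-invariant set. Each of the following conditions on $(v_+f_+,v_-f_-)$ defines a closed subset $Z\subset X_0$:
\begin{enumerate}
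\item[(i)] $f_\eps ap=0$ for some $[p]\in\Lambda$, where $a\in\Gamma$ and $\eps$ are fixed;
\item[(ii)] $qav_\eps=0$ for some $[q]\in\Lambda^*$, where $a\in\Gamma$ and $\eps$ are fixed;
\item[(iii)] $f_\eps\gamma v_{\eps'}=0$, where $\gamma\in\Gamma\setminus\{1\}$ and $\eps,\eps'$ are fixed.
\end{enumerate}
We claim that $Z$ has empty interior. If not, finitely many translates of $Z$ cover $X_0$, by minimality. In case (i) these translates have the same form as $Z$. So the closed invariant set of all $[f_\eps]$ occurring in $X_0$ is $\nu^*$-null, which is impossible. Case (ii) is the same, with $\nu$.

In case (iii) fix $\xi=(P_+,P_-)\in X_0$. The set $\{(x,y):(x,y)\xi\in Z\}$ is Zariski closed in $\Gamma\times\Gamma$, and finitely many of its translates cover $\Gamma\times\Gamma$. By connectedness it is all of $\Gamma\times\Gamma$. If $\eps\ne\eps'$ this contradicts $(*)$, applied to $(P_\eps,P_{\eps'})$. If $\eps=\eps'$ it gives $P_\eps\Gamma P_\eps=0$, which contradicts irreducibility.

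By Baire's theorem some point of $X_0$ lies in none of the countably many sets $Z$. Every element of the compact closure of $\{\widehat\gamma:\gamma\in D\}$ is a multiple either of an element of $D$, or of some $apqb$ with $a,b\in\Gamma$, $[p]\in\Lambda$, $[q]\in\Lambda^*$. So the four functions $A\mapsto f_\eps Av_{\eps'}$ have no zero on this closure, and $\kappa$ exists.
\end{proof}

\subsection{The induction step}
\begin{lemma}\label{lem:step}
Let $H$ be sparse and $E\subset\Gamma\setminus H$ finite. Let $a_1,\dots,a_k,b_1,\dots,b_k\in\Gamma$ lie in pairwise distinct left cosets of $H$. Then for some $g\in\Gamma$ the elements $t_i=b_i^{-1}ga_i$, together with the basis of $H$, freely generate a sparse subgroup disjoint from $E$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:position} with $C=\{1,a_1,\dots,a_k,b_1,\dots,b_k\}$. Put $\rho=\kappa^2/2$ and $\eta=\kappa^2/10$. Call $M$ \emph{aligned} if $M=\lambda(v_\eps f_{\eps'}+R)$ for some signs, some $\lambda\ne0$ and some $R$ with $\|R\|\le\eta$. We have
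$$\frac{\kappa^2-\eta}{1+\eta}\ge\rho,\qquad \frac{\kappa-2\eta-\eta^2}{(1+\eta)^2}\ge\rho .$$
So expanding the products gives, for aligned $M,M'$ and all signs,
\begin{align}
|f_\eps\gamma M\gamma'v_{\eps'}|&\ge\rho\|\gamma\|\|M\|\|\gamma'\| &&(\gamma,\gamma'\in D),\label{eq:a}\\
\|\gamma M\gamma'\|&\ge\rho\|\gamma\|\|M\|\|\gamma'\| &&(\gamma,\gamma'\in D\cup\{1\}),\label{eq:b}\\
\|M\gamma M'\|&\ge\rho\|M\|\|\gamma\|\|M'\| &&(\gamma\in D).\label{eq:c}
\end{align}
Let $0<\tau\le\rho\eta/2$, to be specified below. Choose $g\in\Gamma$ such that $\|\widehat{g^{\pm1}}-v_\pm f_\pm\|\le\tau$. Then $\theta(g^{\pm1})\le\tau$.

\smallskip\noindent\textbf{Reduced words.}
A reduced word with $m\ge1$ letters $t_i^{\pm1}$ has the form
$$w=h_0t_{i_1}^{\eps_1}h_1\cdots t_{i_m}^{\eps_m}h_m=\gamma_0g^{\eps_1}\gamma_1\cdots g^{\eps_m}\gamma_m ,$$
with $h_j\in H$ and $\gamma_j\in Ch_jC^{-1}$. For $0<j<m$ we have $\gamma_j=ch_jc'^{-1}$, with $c,c'$ among the $a_i,b_i$. If $\gamma_j=1$ then $cH=c'H$, so $c=c'$ and $h_j=1$. The two neighbouring letters are then mutually inverse, which is excluded. Hence $\gamma_j\in D$ for $0<j<m$.

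Call $M=g^{\eps_1}\gamma_1\cdots\gamma_{m-1}g^{\eps_m}$ the \emph{core} of $w$. We show by induction on $m$ that it is aligned. This is clear for $m=1$. For $m\ge2$ write $M=g^{\eps}Ag^{\eps'}$. Either $A=\gamma_1$, or $A=\gamma_1M'\gamma_{m-1}$ with $M'$ a shorter core. By Lemma \ref{lem:position} or by \eqref{eq:a}, $|f_\eps Av_{\eps'}|\ge\rho\|A\|$. Now $M$ is a multiple of $\widehat{g^\eps}A\widehat{g^{\eps'}}$, which is within $2\tau\|A\|\le\eta\rho\|A\|$ of $(f_\eps Av_{\eps'})\,v_\eps f_{\eps'}$. So $M$ is aligned.

\smallskip\noindent\textbf{Freeness and (S2).}
Using \eqref{eq:b} once and \eqref{eq:c} $m-1$ times, we get $\|w\|\ge\rho^m\prod_j\|\gamma_j\|\prod_j\|g^{\eps_j}\|$. There is a constant $K$, depending only on $C$, with $\theta(\gamma_j)\le K\theta(h_j)$. Since $\|{\wedge^2}(\cdot)\|$ is submultiplicative,
$$\theta(w)\le K\,(K\tau\rho^{-2})^m\prod_{j=0}^m\theta(h_j).$$
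Put $T=\sum_{h\in H}\theta(h)^s$. Summing over all reduced words with $m\ge1$ gives
$$\sum_w\theta(w)^s\le K^sT\sum_{m\ge1}\bigl(2kT(K\tau\rho^{-2})^s\bigr)^m .$$
The right side tends to $0$ with $\tau$. Choose $\tau$ so that it is smaller than $\theta(e)^s$ for every $e\in E\cup\{1\}$. Then no such word represents an element of $E\cup\{1\}$. So the new group is free on the stated basis, misses $E$ and satisfies (S2).

\smallskip\noindent\textbf{Condition (S1).}
By (S1) for $H$ there is $\delta_1>0$ with $\|chh'c'^{-1}\|\ge\delta_1\|ch\|\|h'c'^{-1}\|$ whenever $c,c'\in C$ and $hh'$ involves no cancellation. Let $uw$ be a product without cancellation in the new group. Suppose neither factor is in $H$, and write $u=\gamma M\gamma'$, $w=\gamma''M'\gamma'''$ with cores $M,M'$. The core of $uw$ is $M\gamma'\gamma''M'$, and $\gamma'\gamma''\in D$. By \eqref{eq:b} and \eqref{eq:c},
$$\|uw\|\ge\rho^2\|\gamma\|\|M\|\|\gamma'\gamma''\|\|M'\|\|\gamma'''\|\ge\rho^2\delta_1\|u\|\|w\|.$$
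If $u\in H$ and $w\notin H$, then \eqref{eq:b} gives $\|uw\|\ge\rho\|u\gamma''\|\|M'\|\|\gamma'''\|\ge\rho\delta_1\|u\|\|w\|$. The case $u\notin H$, $w\in H$ is symmetric, and the case $u,w\in H$ is given.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}
Let $H\ne\Gamma$ be sparse. Lemma \ref{lem:step} with $k=1$ gives $t$ such that $\langle H,t\rangle=H*\langle t\rangle$, so $H\cap tHt^{-1}=1$. Hence every nontrivial element of $\Gamma$ has a conjugate outside $H$.

Enumerate the nontrivial elements $\gamma_1,\gamma_2,\dots$ of $\Gamma$, and also all tuples $(a_1,\dots,a_k,b_1,\dots,b_k)$ in $\Gamma$, for all $k$. We construct increasing sparse subgroups $H_j$ and increasing finite sets $E_j\subset\Gamma\setminus H_j$, starting with $H_0=1$ and $E_0=\{\gamma_1\}$. If the entries of the $j$th tuple lie in distinct cosets of $H_{j-1}$, let $H_j$ be given by Lemma \ref{lem:step}, with $E=E_{j-1}$. Otherwise let $H_j=H_{j-1}$. Then form $E_j$ by adding to $E_{j-1}$ a conjugate of $\gamma_j$ outside $H_j$.

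The group $H=\bigcup H_j$ is free on the union of the bases, and it misses every $E_j$. So the action on $\Gamma/H$ is faithful. As $\Gamma$ is infinite, so is $\Gamma/H$. If the $2k$ cosets $a_iH,b_iH$ are distinct, then the corresponding cosets were distinct at every stage. So some $g$ satisfies $ga_iH=b_iH$ for all $i$. Thus any two disjoint $k$-tuples of distinct points lie in one orbit. Any two $k$-tuples are both disjoint from a third, so the action is highly transitive. \qed

\section{Zariski dense subgroups}\label{sec:zariski}

Until Section \ref{sec:end} we assume that $\bG$ is simple, adjoint and noncompact, with Lie algebra $\fg$, and that $\Gamma<\bG$ is countable and Zariski dense. There is a complex simple adjoint group $\bS$ such that $\bG$ is either $\bS$ itself or a real form of $\bS$.

\subsection{Small elements}
\begin{definition}
Let $Q$ be a proper parabolic subgroup of $\bG$, or of $\bS$, which is conjugate to its opposite. An element $\gamma$ of that group is \emph{$Q$-small} if there is no conjugate $Q'$ of $Q$ such that $\gamma Q'\gamma^{-1}$ is opposite to $Q'$.
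\end{definition}
\noindent The $Q$-small elements form a Zariski closed, conjugation invariant set.

\begin{lemma}\label{lem:parabolic}
If for some such $Q<\bG$ the group $\Gamma$ has no nontrivial $Q$-small element, then condition (1) of Theorem \ref{thm:linear} holds.
\end{lemma}
\begin{proof}
Fix a Cartan decomposition $\bG=KA^+K$ for which $Q$ is standard. Let $Q^-$ be the standard opposite of $Q$, and let $\fu,\fu^-$ be the Lie algebras of their unipotent radicals, of dimension $d$. The submodule $V\subset\wedge^d\fg$ generated by $\wedge^d\fu$ is irreducible and faithful. Its highest restricted weight space is the line $\wedge^d\fu$. As $Q^-$ is conjugate to $Q$, its lowest one is the line $\wedge^d\fu^-$. Choose an inner product for which $K$ is orthogonal and $A^+$ is symmetric, and let $\Pi_+,\Pi_-$ be the orthogonal projections on these lines.

We check the hypotheses of Proposition \ref{prop:linear}. Irreducibility and connectedness follow from Zariski density. A Zariski dense subgroup of $\bG$ contains a loxodromic element \cite[Chapter 6]{BQ}. Both it and its inverse are proximal on $V$, so $X\ne\emptyset$. By the Cartan decomposition every point of $X$ has the form $(k\Pi_+k',k'^{-1}\Pi_-k^{-1})$ with $k,k'\in K$. For $x\in\bG$ we have $\Pi_+x\Pi_-\ne0$ exactly when $x\fu^-$ is a complement to the Lie algebra of $Q^-$, that is, when $xQ^-x^{-1}$ is opposite to $Q^-$. So if $\gamma$ is not $Q$-small, the inequation in $(*)$ has a solution $y\in\bG$. By Zariski density it has one in $\Gamma$.
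\end{proof}

\begin{note}
This already proves Theorem \ref{thm:intro}(2). Let $Q<\PGL_n(\R)$ be the stabilizer of a line and a hyperplane containing it. If $\gamma$ is $Q$-small, then $(f\gamma v)(f\gamma^{-1}v)=0$ whenever $fv=0$. The flag variety is irreducible, so one of the two factors vanishes identically on it. Then every vector is an eigenvector, and $\gamma=1$.
\end{note}

\subsection{Long and short roots}
Fix a maximal torus $T<\bS$ and root vectors $e_\alpha$. For a root $\alpha$ let $Q_\alpha\supset T$ be the parabolic subgroup whose roots are the $\alpha'$ with $(\alpha',\alpha)\ge0$. It is both conjugate and opposite to $Q_{-\alpha}$, and its conjugacy class depends only on the length of $\alpha$. We speak accordingly of \emph{long-small} and \emph{short-small} elements of $\bS$. In types $A,D,E$ all roots are long. We use the following facts on closures of unipotent classes \cite[Chapters 4, 6, 8]{CM}.
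\begin{itemize}
\item In a simple group, the closure of a nontrivial unipotent class contains $\exp e_\alpha$ for $\alpha$ long.
\item In types $C_r,F_4,G_2$ it also contains $\exp e_\alpha$ for $\alpha$ short, unless it is the class of long root elements.
\item In type $B_r$, where $\bS=\SO_{2r+1}(\C)$, it contains $\exp e_\alpha$ for $\alpha$ short, unless its elements $u$ satisfy $(u-1)^2=0$.
\end{itemize}

\begin{lemma}\label{lem:roots}
\begin{enumerate}
\item A long-small element is conjugate to some $s\in T$ with $\alpha(s)=1$ for all long roots $\alpha$. In particular it has finite order, and it is trivial in types $A,D,E$.
\item A nontrivial short-small element $u$ is a long root element in types $C_r,F_4,G_2$, and satisfies $(u-1)^2=0$ in type $B_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conjugates of $Q_\alpha$ under $\langle T,\exp\C e_{\pm\alpha}\rangle$ form a projective line, on which this group is $2$-transitive. So any two of them are opposite, and a $Q_\alpha$-small element of this group acts trivially on the line. Hence for $t\in T$ and $z\in\C$,
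\begin{equation}\label{eq:test}
t\exp(ze_\alpha)\text{ is $Q_\alpha$-small}\quad\Longrightarrow\quad\alpha(t)=1\text{ and }z=0.
\end{equation}
Let $\gamma=su$ be the Jordan decomposition of a small element, conjugated so that $s\in T$. All elements in the closure of the class of $\gamma$ are small as well, and $s$ is one of them. By \eqref{eq:test}, $\alpha(s)=1$ for all roots of the relevant length.

(1) The roots of the connected centralizer $Z$ of $s$ include all long roots, and these have full rank. So every simple factor of $Z$ has a root that is long in $\bS$. If $u\ne1$, the closure of its $Z$-class therefore contains $\exp e_\alpha$ for a long root $\alpha$. Then $s\exp e_\alpha$ is long-small, contrary to \eqref{eq:test}. So $\gamma=s$. The last assertion holds because $\bS$ is adjoint.

(2) The short roots generate the root lattice, so $s=1$. By \eqref{eq:test} the closure of the class of $u$ contains no $\exp e_\alpha$ with $\alpha$ short. Now apply the facts above.
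\end{proof}

\begin{lemma}\label{lem:both}
If condition (1) of Theorem \ref{thm:linear} fails, then $\bS$ has two root lengths, and $\Gamma$ contains a nontrivial long-small element and a nontrivial short-small element.
\end{lemma}
\begin{proof}
Let $\beta$ be the highest restricted root of $\bG$, with root space $\fg_\beta$. Define $Q_\beta<\bG$ as above, using restricted roots, and let $B$ be the Killing form. Write $x\in\bG$ in Bruhat form $b\dot wb'$. The elements $b,b'$ normalize $Q_\beta$ and $\fg_\beta$, so
\begin{equation}\label{eq:bruhat}
xQ_\beta x^{-1}\text{ is opposite to }Q_\beta\iff w\beta=-\beta\iff B(x\fg_\beta,\fg_\beta)\ne0 .
\end{equation}
The same holds in $\bS$, for its highest root. By Lemma \ref{lem:parabolic} there is a nontrivial $Q_\beta$-small element $s\in\Gamma$. The complex span of $\fg_\beta$ contains a long root vector $e$ of $\bS$. So $B(xsx^{-1}e,e)=0$ for all $x\in\bG$, and hence for all $x\in\bS$. By \eqref{eq:bruhat} for $\bS$, the element $s$ is long-small. By Lemma \ref{lem:roots} the type is $B$, $C$, $F$ or $G$.

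For $\alpha$ short, the class of $Q_\alpha$ comes from a parabolic subgroup of $\bG$. This is clear if $\bG$ is complex or split. The other noncompact forms are $\SO(p,q)$ with $p+q$ odd, $\PSp(p,q)$ and $F_4^{-20}$. There the subgroup is respectively the stabilizer of an isotropic line, the stabilizer of an isotropic quaternionic line, and the minimal parabolic subgroup. Lemma \ref{lem:parabolic} gives a nontrivial element of $\Gamma$ which is small for this subgroup. It is short-small since $\bG$ is Zariski dense in $\bS$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}\label{sec:end}
The last sentence of the theorem follows from Lemmas \ref{lem:roots}(1) and \ref{lem:both}. The implication (1)$\Rightarrow$(2) is trivial.

(2)$\Rightarrow$(3): Hull and Osin \cite{HO} proved that a countable group with a faithful highly transitive action either satisfies no mixed identity or contains the finitary alternating group of an infinite set. The latter group is not linear.

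(3)$\Rightarrow$(1): If nontrivial normal subgroups $M\ni a$ and $N\ni b$ commute, then $[a,xbx^{-1}]$ is a mixed identity. So $\Gamma$ has trivial center, and a finite intersection of nontrivial normal subgroups is nontrivial. Hence $\Gamma$ embeds, with Zariski dense image, in one simple factor of the adjoint group. We may thus assume that $\bG$ is simple and adjoint.

Suppose (1) fails. Let $s$ and $u$ be the long-small and short-small elements of Lemma \ref{lem:both}, and put $a=xux^{-1}$. As $u$ has infinite order, the subgroup of $\Gamma*\langle x\rangle$ generated by $\Gamma$ and $a$ is $\Gamma*\langle a\rangle$, with $\langle a\rangle$ infinite cyclic. So it suffices to find a nontrivial element of $\langle s\rangle*\langle a\rangle$ that vanishes for every value of $x$.

In types $C_r,F_4,G_2$, both $a$ and $sas^{-1}$ are long root elements. By the Bruhat decomposition they are simultaneously conjugate into the root groups of two long roots $\alpha,\alpha'$. As $s$ is long-small, $\alpha'\ne-\alpha$. Then $2\alpha+\alpha'$ and $\alpha+2\alpha'$ are too long to be roots, and so
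$$[a,[a,sas^{-1}]]=1 .$$

In type $B_r$, Lemma \ref{lem:roots} gives $s=-r_w$, where $r_w$ is the reflection in a nonisotropic vector $w$, and $a=1+N$ with $N^2=0$. Since $a^{-1}=1-N$, the map $N$ is skew. So $z=Nw$ is isotropic and orthogonal to $w$, which gives $r_{w+z}(w)=-(w+2z)$. As $a^jsa^{-j}=-r_{w+jz}$, we obtain
$$(asa^{-1})\,s\,(asa^{-1})=a^2sa^{-2}.$$
In both cases $\Gamma$ satisfies a mixed identity, contrary to (3). \qed

\section{Final remarks and questions}

\subsection{Orbits of generating tuples}
Theorem \ref{thm:main} does not count the redundant orbits, and it says nothing about the other orbits. For general infinite simple groups the latter can be single points, by a theorem of Coulon and Fournier-Facio \cite{CF}.

\begin{question}
If $G$ and $n$ are as in Theorem \ref{thm:main}, is there only one redundant orbit?
\end{question}

The center of $\Out(F_2)$ prevents it from having any faithful highly transitive action. For a Tarski monster $G$ that is not periodic, we have not excluded that $\Out(F_2)$ acts highly transitively, with a kernel, on $\bar V_2(G)$.

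\subsection{Other linear groups}
Theorem \ref{thm:linear} does not cover disconnected Zariski closures, positive characteristic, or groups whose archimedean embeddings are all bounded.

\begin{question}
Does every finitely generated linear group that satisfies no mixed identity admit a faithful highly transitive action?
\end{question}

\end{document}
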